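\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Expl}[Thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}[1]{{\rm E}(#1)}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\dimc}{\dim_{\rm comb}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sig}{\sigma}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\renewcommand{\rho}{\varrho}

\title[Higher Rank Lattices and Hyperconvex Spaces]
{Higher Rank Lattices and Finite Dimensional Hyperconvex Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

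\begin{abstract}
We prove that an irreducible lattice in a semisimple real Lie group of rank at least two has a fixed point whenever it acts by isometries on a hyperconvex metric space of finite dimension. This extends the non-archimedean superrigidity theorem of Margulis to targets that carry no algebraic structure.

The same method shows that these lattices have a fixed point for every cellular action on a piecewise Euclidean CAT(0) complex with finitely many shapes, whatever its dimension.
\end{abstract}

\maketitle


\section{Introduction}

Hyperconvex spaces form a theory of non-positive curvature in which $l_\infty^n$ takes the place of Euclidean space. Finite dimensional examples are plentiful. They arise from cube complexes and median spaces \cite{Bow}, from injective hulls of hyperbolic and Helly groups \cite{Lan,CCGHO} and from Bruhat--Tits buildings \cite{Hae2}, and the gluing theorems of Miesch and Pav\'on \cite{MieP} produce many more. One would like to know which groups can be studied through actions on such spaces. We show that higher rank lattices, which are among the basic examples of CAT(0) geometry, act on them only with fixed points.

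Recall that a non-empty metric space $(X,d)$ is \emph{hyperconvex} if closed balls $B(x_i,r_i)$ have a common point as soon as $d(x_i,x_j)\le r_i+r_j$ for all $i,j$. By \cite{Aro}, this is equivalent to $X$ being injective. We write $\dim X$ for the supremum of the covering dimensions of the compact subsets of $X$.

A \emph{higher rank lattice} is an irreducible lattice $\Gam$, cocompact or not, in a connected semisimple real Lie group $G$ with trivial center, no compact factors and real rank at least two. A finite center could be allowed, see Remark~\ref{rem:center}.

Our main result is the following:

\begin{Thm}\label{thm:main}
Every isometric action of a higher rank lattice on a hyperconvex metric space $X$ with $\dim X<\infty$ has a fixed point.
\end{Thm}

The space need not be proper or polyhedral, and its dimension is unrelated to $G$. Several special cases are known rigidity theorems. For a non-archimedean local field $K$, the extended building of ${\rm GL}_n(K)$ carries an invariant hyperconvex metric \cite{Hae2}. For this space, Theorem~\ref{thm:main} is the theorem of Margulis \cite{Mar} that representations $\Gam\to{\rm GL}_n(K)$ are bounded. Finite dimensional CAT(0) cube complexes were treated by Chatterji, Fern\'os and Iozzi \cite{CFI}, and median spaces of finite rank by Fioravanti \cite{Fio}. These proofs use algebraic groups or walls, and a general hyperconvex space offers neither. Property (T) does not imply the conclusion, see Example~\ref{ex:sharp}.

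Passing to injective hulls gives a statement about arbitrary metric spaces. It involves the combinatorial dimension of Dress \cite{Dre}, which is recalled in Section~\ref{sec:dim}.

\begin{Cor}\label{cor:main}
Let $\Gam$ be a higher rank lattice.
\begin{enumerate}[(i)]
\item Every isometric action of $\Gam$ on a metric space of finite combinatorial dimension has bounded orbits.
\item Every homomorphism from $\Gam$ to a Helly group has finite image.
\end{enumerate}
\end{Cor}

By \cite{HuaO}, part (ii) applies for instance to Garside groups and to Artin groups of type FC.

We then turn to CAT(0) spaces. Farb \cite{Far} studied property ${\rm FA}_n$, the fixed point property for actions on $n$-dimensional CAT(0) complexes. His method relies on nilpotent subgroups, and it leaves open whether cocompact lattices in simple groups of rank $r$ have ${\rm FA}_{r-1}$. For cocompact lattices in ${\rm SL}_m(\R)$, Fr\c{a}czyk and Lowe \cite{FraL} obtained ${\rm FA}_{\lfloor m/8\rfloor-1}$. Part (ii) below gives ${\rm FA}_{r-1}$ in general, and part (i) removes the bound on the dimension for Euclidean cells.

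\begin{Thm}\label{thm:cat}
Let a higher rank lattice $\Gam<G$ act by isometries on a complete {\rm CAT(0)} space $X$. Then $\Gam$ has a fixed point in each of the following cases:
\begin{enumerate}[(i)]
\item $X$ is a piecewise Euclidean complex with finitely many isometry types of cells, and the action is cellular.
\item $G$ is simple and $\dim X$ is smaller than the real rank of $G$.
\end{enumerate}
\end{Thm}

The proofs have two steps. In Section~\ref{sec:averaging}, we repeatedly average an equivariant map $G\to X$ along one element $a\in G$. In the limit, the distances along the centralizer of $a$ become constant, which yields an invariant pseudometric on that centralizer. In finite combinatorial dimension such a pseudometric collapses every circle subgroup, and this forces a certain random walk on $\Gam$ to have no drift in $X$. In Section~\ref{sec:drift}, we pass from vanishing drift to a fixed point.

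Combining induction, centralizers and ergodicity is an idea of Margulis \cite{Mar}. For lattices in products, it was carried over to convex metric spaces in \cite{Mon,GKM}. The division into two steps follows Haettel's work on hyperbolic targets \cite{Hae1}. The second step is modeled on the results of Izeki \cite{Ize} and Izeki--Karlsson \cite{IzeK} for CAT(0) spaces, where vanishing drift makes Busemann functions affine. As hyperconvex spaces are not strictly convex, we replace their harmonic maps by fixed points of an operator that involves all iterated convex combinations of an orbit.


\section{Finite Dimensional Spaces and Conical Bicombings}\label{sec:dim}

This section contains the geometric lemmas. No lattice is involved yet.

Isbell's \emph{injective hull} $\E X$ of a metric space $X$ is a hyperconvex space containing $X$. It embeds isometrically into every hyperconvex space containing $X$, and isometric group actions on $X$ extend to it. If $F$ is finite, $\E F$ is a compact polyhedron. We refer to \cite{Dre,Lan} for these facts. The \emph{combinatorial dimension} of $X$ is
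\[
\dimc X:=\sup\{\dim\E F : F\subset X \text{ finite}\}.
\]
Put $I_n:=\{\pm1,\dots,\pm(n+1)\}$. We use the criterion of Dress in the form given in \cite{JorL}.

\begin{Thm}\cite[Theorem~9]{Dre}.\label{thm:dress}
One has $\dimc X\le n$ if and only if for every family $(x_i)_{i\in I_n}$ in $X$ there is a permutation $\pi\ne-{\rm id}$ of $I_n$ with
\begin{equation}\label{eq:dress}
\sum_{i\in I_n}d(x_i,x_{-i})\le\sum_{i\in I_n}d(x_i,x_{\pi(i)}).
\end{equation}
\end{Thm}

A pseudometric space $(Y,\delta)$ is \emph{finitely representable} in $X$ if for every finite $F\subset Y$ and every $\eps>0$ there is a map $F\to X$ changing all distances by at most $\eps$. Since $I_n$ has only finitely many permutations, the condition in Theorem~\ref{thm:dress} passes from $X$ to every such $Y$. For the same reason it passes to ultralimits of rescaled copies of $X$.

\begin{Lem}\label{lem:dimensions}
Every metric space satisfies $\dim X\le\dimc X$. If $X$ is hyperconvex, equality holds.
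\end{Lem}

\begin{proof}
Let $K\subset X$ be compact and let $F\subset K$ be a finite $\eps$-net. The inclusion $F\to\E F$ extends to a $1$-Lipschitz map $K\to\E F$, whose fibers have diameter at most $4\eps$. So $K$ admits maps with arbitrarily small fibers to polyhedra of dimension at most $\dimc X$, and hence $\dim K\le\dimc X$. If $X$ is hyperconvex, it contains a copy of $\E F$ for every finite $F\subset X$.
\end{proof}

The next lemma is what separates real from $p$-adic groups in our argument.

\begin{Lem}\label{lem:circle}
Let $\delta$ be a continuous translation invariant pseudometric on $\R/\Z$ which is finitely representable in a space $X$ with $\dimc X\le n$. Then $\delta=0$.
\end{Lem}

\begin{proof}
Suppose that $M:=\max\delta>0$, and let $s>0$ be minimal with $\delta(0,s)=M$. Thus $\delta(t,t')<M$ for all real $t,t'$ with $|t-t'|<s$. Choose $0<t_1<\dots<t_{n+1}<s$ and put $x_i:=t_i$ and $x_{-i}:=t_i+s$. For $i,j>0$ we have $\delta(x_i,x_{-i})=M$ and
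\[
\delta(x_i,x_j)<M,\qquad \delta(x_{-i},x_{-j})<M,\qquad \delta(x_i,x_{-j})<M \ \text{ if } j<i.
\]
If $\pi$ satisfies \eqref{eq:dress} for $\delta$, then every term on the right equals $M$. Hence for all $i>0$ we get $\pi(i)\le-i$ and $0<\pi(-i)\le i$. This forces $\pi=-{\rm id}$, a contradiction.
\end{proof}

A \emph{conical bicombing} on $X$ is a map $\sig\colon X\times X\times[0,1]\to X$ such that $\sig(x,y,\cdot)$ is a constant speed geodesic from $x$ to $y$ and
\begin{equation}\label{eq:conical}
d(\sig(x,y,t),\sig(x',y',t))\le(1-t)\,d(x,x')+t\,d(y,y').
\end{equation}
Such a map is continuous. Every hyperconvex space has a conical bicombing that is equivariant under all isometries \cite[Proposition~3.8]{Lan}, and so does every CAT(0) space.

A set $C\subset X$ is \emph{convex} if $\sig(C\times C\times[0,1])\subset C$. A function $f\colon C\to\R$ is \emph{convex} if $f(\sig(x,y,t))\le(1-t)f(x)+tf(y)$ for all $x,y,t$, and \emph{affine} if equality always holds. By \eqref{eq:conical}, every function $d(z,\cdot)$ is convex.

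\begin{Lem}\label{lem:cubes}
Let $X$ be a space with a conical bicombing, and let $C\subset X$ be a convex set with at least two points and $\dim C<\infty$.
\begin{enumerate}[(i)]
\item The continuous affine functions on $C$ form a finite dimensional vector space.
\item There is no sequence $(z_j)$ in $C$ with $d(z_j,y)-d(z_j,y')\to0$ for all $y,y'\in C$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (i), let $f_1,\dots,f_k$ be continuous affine functions that are linearly independent modulo constants, and put $f:=(f_1,\dots,f_k)$. There are $y_0,\dots,y_k\in C$ whose images span a $k$-simplex $\Delta\subset\R^k$. Starting from $y_0$ and coning with $\sig$ successively to $y_1,\dots,y_k$, we obtain a continuous map $s\colon\Delta\to C$ with $f\circ s={\rm id}$. It is an embedding, so $k\le\dim C$.

For (ii), call a continuous map $F\colon[0,1]^k\to C$ a \emph{$k$-cube} if opposite facets have disjoint images. By Lebesgue's covering theorem, the image of a $k$-cube has dimension at least $k$. So there is a $k$-cube $F$ with $k\ge1$ maximal. Let $K$ be its image, and choose $\eta>0$ such that the images of opposite facets are at distance at least $3\eta$.

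Suppose that $(z_j)$ is a sequence as in (ii). The convergence is uniform on $K\times K$, so some $z=z_j$ satisfies $|d(z,y)-d(z,y')|<\eta$ for all $y,y'\in K$. As $K$ has diameter at least $3\eta$, it follows that $d(z,\cdot)>\eta$ on $K$. Define
\[
F'(u,t):=\sig\Bigl(F(u),z,\frac{t\eta}{d(F(u),z)}\Bigr),\qquad (u,t)\in[0,1]^k\times[0,1].
\]
Since $d(F'(u,t),F(u))\le\eta$, the first $k$ pairs of opposite facets still have disjoint images. So does the last pair, because
\[
d(z,F'(u,1))=d(z,F(u))-\eta<d(z,F'(u',0))
\]
for all $u,u'$. Hence $F'$ is a $(k+1)$-cube, contrary to the choice of $k$.
\end{proof}


\section{Averaging along a Centralizer}\label{sec:averaging}

From now on $\Gam<G$ is a higher rank lattice. It is finitely generated. We fix a finite symmetric generating set $S$ and denote the word length by $|\cdot|$.

\begin{Def}
A \emph{$\Gam$-space} is a non-empty complete metric space $X$ with an isometric action of $\Gam$ and a $\Gam$-equivariant conical bicombing $\sig$. For $x\in X$ we put $D(x):=\max_{s\in S}d(x,sx)$.
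\end{Def}

Let $\theta$ be a Cartan involution of the Lie algebra $\mathfrak g$, let $G=K\exp(\fa)K$ be an associated Cartan decomposition, and let $\|g\|$ be the distance from $K$ to $gK$ in the symmetric space $G/K$. Normalize the Haar measure $m$ so that $\Gam\backslash G$ has mass one. Given a Borel set $\Omega$ with $G=\bigsqcup_{\gam}\gam\Omega$, define $[y]\in\Gam$ by $y\in[y]\Omega$, and put
\[
\kappa(y,g):=[y]^{-1}[yg]\qquad(y,g\in G).
\]
This depends only on $\Gam y$ and $g$, and $\kappa(y,gg')=\kappa(y,g)\kappa(yg,g')$. Integrals in $y$ are taken over $\Gam\backslash G$. We need three known facts.
\begin{enumerate}
\item[(F1)] One can choose $\Omega$ such that $L_2(g):=\bigl(\int|\kappa(y,g)|^2\,dy\bigr)^{1/2}$ is finite for all $g\in G$. This is clear if $\Gam$ is cocompact. In general it is due to Shalom \cite[Section~2]{Sha} and rests on \cite{LMR}; see also \cite[Section~8]{BFGM}. We fix such an $\Omega$.
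\item[(F2)] Every $a\in\exp(\fa)\setminus\{1\}$ acts ergodically on $\Gam\backslash G$. This is Moore's theorem \cite[Theorem~2.2.6]{Zim}.
\item[(F3)] $H^1(\Gam,\rho)=0$ for every finite dimensional orthogonal representation $\rho$, see \cite[Chapter~IX]{Mar}. For simple $G$ this follows from property (T).
\end{enumerate}

Let $X$ be a $\Gam$-space with a base point $x_0$. Put $\ell(\gam):=d(x_0,\gam x_0)$ and
\[
L(g):=\int\ell(\kappa(y,g))\,dy=\int d([y]x_0,[yg]x_0)\,dy.
\]
Both $L$ and $L_2$ are Borel, subadditive and invariant under inversion.

\begin{Lem}\label{lem:length}
The following hold:
\begin{enumerate}[(i)]
\item $L_2(g)$ and $L(g)$ are $O(1+\|g\|)$, and $L(g)\to0$ as $g\to1$.
\item $N(v):=\lim_{t\to\infty}L(\exp tv)/t$ is a seminorm on $\fa$, invariant under the Weyl group.
\item If $N=0$, then $L(g)=o(\|g\|)$ as $\|g\|\to\infty$.
\end{enumerate}
\end{Lem}

\begin{proof}
Some sublevel set of $L_2$ has positive measure, so by the Steinhaus theorem $L_2$ is bounded near $1$. By subadditivity it is bounded on compact sets and grows at most linearly. The Cauchy--Schwarz inequality gives
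\[
L(g)\le D(x_0)\,L_2(g)\,m(\Omega\setminus\Omega g^{-1})^{1/2},
\]
and (i) follows. Part (ii) holds because $L$ is subadditive, $\fa$ is abelian, and $L(kgk^{-1})\le L(g)+2L(k)$. For (iii), fix a basis $(v_i)$ of $\fa$ and write $g=k\exp(\sum t_iv_i)k'$ with $k,k'\in K$. Then $\sum|t_i|=O(\|g\|)$ and $L(g)\le\sum L(\exp t_iv_i)+O(1)$.
\end{proof}

The following proposition is the key to all our results. It requires no bound on the dimension.

\begin{Prop}\label{prop:averaging}
Let $X$ be a $\Gam$-space, let $a\in\exp(\fa)\setminus\{1\}$, and let $Z(a)$ be its centralizer in $G$. Then there is a continuous left invariant pseudometric $\delta$ on $Z(a)$ which is finitely representable in $X$ and satisfies
\[
N(v)\le\delta(1,\exp v)\le L(\exp v)\qquad\text{for all }v\in\fa.
\]
\end{Prop}

\begin{proof}
Define maps $\varphi_j\colon G\to X$ by
\[
\varphi_0(y):=[y]x_0,\qquad \varphi_{j+1}(y):=\sig\bigl(\varphi_j(y),\varphi_j(ya),\tfrac12\bigr).
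\]
They are Borel, take countably many values and satisfy $\varphi_j(\gam y)=\gam\varphi_j(y)$. So for $h\in Z(a)$ the function
\[
f_j^h(y):=d(\varphi_j(y),\varphi_j(yh))
\]
is defined on $\Gam\backslash G$. Let $Pf(y):=\frac12(f(y)+f(ya))$. Since $ha=ah$, inequality \eqref{eq:conical} gives
\begin{equation}\label{eq:sub}
f_{j+1}^h\le Pf_j^h.
\end{equation}
In particular, the integrals $\int f_j^h$ decrease from $L(h)$ to a limit $\lambda(h)\ge0$.

\medskip\noindent
\textit{Claim. The functions $f_j^h$ converge in $L^1$ to the constant $\lambda(h)$.}
\medskip

We have $|1+z|<2$ for every $z\ne1$ on the unit circle. Hence the spectral theorem and (F2) show that $P^kf\to\int f$ in $L^2$ for every $f\in L^2$. By density, the same holds in $L^1$. Fix $i$. By \eqref{eq:sub} we have $f_j^h\le P^{j-i}f_i^h$ for $j\ge i$, and therefore
\[
\limsup_{j\to\infty}\int\bigl(f_j^h-\lambda(h)\bigr)^+\le\int f_i^h-\lambda(h).
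\]
The right-hand side tends to $0$ as $i\to\infty$. Since $\int f_j^h\ge\lambda(h)$, the integral of the negative part of $f_j^h-\lambda(h)$ is at most that of the positive part. This proves the claim.

Put $\delta(h,h'):=\lambda(h^{-1}h')$. As the measure on $\Gam\backslash G$ is right invariant, the claim shows that
\[
d(\varphi_j(yh),\varphi_j(yh'))=f_j^{h^{-1}h'}(yh)\longrightarrow\delta(h,h')
\]
in $L^1$. Thus, given a finite set $F\subset Z(a)$ and $\eps>0$, there are $j$ and $y$ such that the map $h\mapsto\varphi_j(yh)$ reproduces $\delta$ on $F$ up to $\eps$. So $\delta$ is a pseudometric, finitely representable in $X$. It is left invariant by definition, and it is continuous because $\lambda\le L$.

Finally, $R_j:=\int d(\varphi_0(y),\varphi_j(y))\,dy\le\frac12\sum_{i<j}\int f_i^a$ is finite, and the triangle inequality gives
\[
L(h^k)\le 2R_j+k\int f_j^h.
\]
Take $h=\exp v$, divide by $k$, and let first $k$ and then $j$ tend to infinity. This yields $N(v)\le\lambda(\exp v)$.
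\end{proof}

\begin{Def}
A metric space $X$ is \emph{${\rm SL}_2$-free} if the following holds for every connected Lie group $H$ with Lie algebra $\mathfrak{sl}_2(\R)$ and finite center: each continuous left invariant pseudometric on $H$ that is finitely representable in $X$ is zero.
\end{Def}

\begin{Lem}\label{lem:free}
If $\dimc X<\infty$, then $X$ is ${\rm SL}_2$-free.
\end{Lem}

\begin{proof}
For a pseudometric $\delta$ as in the definition, $\{h:\delta(1,h)=0\}$ is a subgroup of $H$. It contains all circle subgroups by Lemma~\ref{lem:circle}, and these generate $H$.
\end{proof}

\begin{Prop}\label{prop:N}
If a $\Gam$-space is ${\rm SL}_2$-free, then $N=0$.
\end{Prop}

\begin{proof}
Let $\alpha$ be a restricted root and let $0\ne u\in\mathfrak g_\alpha$. Then $u$, $\theta u$ and the coroot $v_\alpha\in\fa$ span a copy of $\mathfrak{sl}_2(\R)$. The corresponding connected subgroup $H$ has finite center, as $G$ is linear. Since the rank is at least two, there is a non-zero $v\in\ker\alpha$, and $H$ centralizes $a:=\exp v$. The pseudometric of Proposition~\ref{prop:averaging} vanishes on $H$, so $N(v_\alpha)=0$. The coroots span $\fa$, hence $N=0$.
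\end{proof}

It remains to bring this information back to $\Gam$. For a probability measure $\mu$ on $\Gam$, let $w_k$ be the product of $k$ independent elements of law $\mu$. A $\Gam$-space has \emph{vanishing drift} if $\Ex\,d(x,w_kx)=o(k)$ for one, and hence every, point $x$. The next lemma is a variant of Furstenberg's discretization \cite{Fur}. We prove it with the splitting technique of \cite{Num}.

\begin{Lem}\label{lem:measure}
There is a probability measure $\mu$ on $\Gam$ with full support and $\sum_\gam\mu(\gam)|\gam|<\infty$ for which every $\Gam$-space with $N=0$ has vanishing drift.
\end{Lem}

\begin{proof}
Let $p$ be a continuous positive probability density on $G$ with $\int_G\|g\|\,p(g)\,dg<\infty$. Let $Y_0,g_1,g_2,\dots$ be independent, with $Y_0$ uniform in $\Omega$ and each $g_k$ of density $p$. Put $Y_k:=Y_0g_1\cdots g_k$. Choose a relatively compact Borel set $B\subset\Omega$ of positive measure and $p_0>0$ with $p\ge2p_0$ on $B^{-1}B$. Whenever $Y_{k-1}$ and $Y_k$ lie in the same translate $\gam B$, we \emph{mark} the time $k$ with probability $p_0/p(g_k)$, using an independent coin.

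The sequence $(\Gam Y_{k-1},g_k)$ together with the marks is stationary. It is ergodic because $p>0$. By Birkhoff's theorem, the marked times $\tau_0<\tau_1<\dots$ almost surely satisfy $\tau_i/i\to(p_0\,m(B)^2)^{-1}$.

Put $\gam_i:=[Y_{\tau_i}]=[Y_{\tau_i-1}]$. Given the history up to time $k-1$ and the event that $k$ is marked, $Y_k$ is uniform in $[Y_{k-1}]B$. Since the construction is $\Gam$-equivariant, the increments $\gam_{i-1}^{-1}\gam_i$ are independent and have a common law $\mu$. It has full support, because an unmarked step from $B$ to any $\gam B$, followed by a marked step, has positive probability. Moreover,
\[
\sum_{i=1}^n|\gam_{i-1}^{-1}\gam_i|\le\sum_{k=1}^{\tau_n}|\kappa(Y_{k-1},g_k)|.
\]
By Lemma~\ref{lem:length}(i) and Birkhoff's theorem, the right-hand side is almost surely $O(n)$. The strong law of large numbers now shows that $\mu$ has finite first moment.

Let $X$ be a $\Gam$-space with $N=0$. Lemma~\ref{lem:length}(iii) gives
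\[
\Ex\,\ell([Y_k])=\Ex\,L(g_1\cdots g_k)=o(k).
\]
By Kingman's subadditive ergodic theorem, $\ell([Y_k])=o(k)$ almost surely. Hence $\ell(\gam_0^{-1}\gam_n)=o(n)$ almost surely, and Kingman's theorem, applied now to the random walk, gives $\Ex\,\ell(w_n)=o(n)$.
\end{proof}


\section{Actions with Vanishing Drift}\label{sec:drift}

We fix the measure $\mu$ of Lemma~\ref{lem:measure}. Up to and including Proposition~\ref{prop:class}, we use only that $\Gam$ is finitely generated and satisfies (F3), and that $\mu$ has full support and finite first moment.

Define \emph{expressions} recursively: every $\gam\in\Gam$ is an expression, and so is $(e,e',t)$ whenever $e,e'$ are expressions and $t\in(0,1)$ is rational. There are countably many of them. An expression $e$ determines a finitely supported probability measure $\mu_e$ on $\Gam$ and a self-map of every $\Gam$-space. For $e=\gam$ these are the Dirac mass at $\gam$ and the map $x\mapsto\gam x$, and
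\[
\mu_{(e,e',t)}:=(1-t)\mu_e+t\mu_{e'},\qquad (e,e',t)(x):=\sig(e(x),e'(x),t).
\]
These maps are $1$-Lipschitz by \eqref{eq:conical}. The closure $C(x)$ of the set of all points $e(x)$ is separable, convex and $\Gam$-invariant. By induction, every convex function $f$ on $C(x)$ satisfies
\begin{equation}\label{eq:jensen}
f(e(x))\le\sum_\gam\mu_e(\gam)f(\gam x).
\end{equation}

There are a sequence $(e_i)_{i\ge1}$ in which every expression occurs and numbers $c_i>0$ such that
\[
\mu=\sum_ic_i\,\mu_{e_i}.
\]
Indeed, as $\mu$ has full support, we can give the $j$-th expression $e$ a weight $c>0$ with $c\mu_e\le2^{-j-1}\mu$. What remains of $\mu$ is a positive combination of Dirac masses. Note that $\sum c_i=1$. On any $\Gam$-space, define
\[
T_1x:=e_1(x),\qquad T_kx:=\sig\Bigl(T_{k-1}x,\,e_k(x),\,\frac{c_k}{c_1+\dots+c_k}\Bigr).
\]
Let $M_i:=\sum_\gam\mu_{e_i}(\gam)|\gam|$ and $M:=\sum c_iM_i<\infty$. Convexity of $d(x,\cdot)$ gives $d(x,e_k(x))\le M_kD(x)$ and $d(x,T_{k-1}x)\le MD(x)/c_1$. Therefore
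\begin{equation}\label{eq:tail}
d(T_{k-1}x,T_kx)\le\frac{c_k}{c_1}\Bigl(\frac M{c_1}+M_k\Bigr)D(x).
\end{equation}
This is summable, so $Tx:=\lim T_kx$ exists and lies in $C(x)$. The map $T$ is $1$-Lipschitz, and every convex Lipschitz function $f$ on $C(x)$ satisfies
\begin{equation}\label{eq:jensenT}
f(Tx)\le\sum_ic_if(e_i(x))\le\sum_\gam\mu(\gam)f(\gam x).
\end{equation}

\begin{Lem}\label{lem:almost}
If a $\Gam$-space $X$ has vanishing drift, then $\inf_{x\in X}d(x,Tx)=0$.
\end{Lem}

\begin{proof}
For $0<t<1$, the contraction principle gives a point $x_t=\sig(x_0,Tx_t,t)$. Put $f(\gam):=d(\gam^{-1}x_0,x_t)$. By convexity of $d(\gam^{-1}x_0,\cdot)$ and \eqref{eq:jensenT},
\[
f(\gam)\le(1-t)\,\ell(\gam)+t\sum_\beta\mu(\beta)f(\gam\beta).
\]
We iterate this inequality. Since $t^k\,\Ex f(w_k)\to0$, we get $f(1)\le(1-t)\sum_kt^k\,\Ex\,\ell(w_k)$. Consequently,
\[
d(x_t,Tx_t)=\frac{1-t}t\,f(1)\le\frac{(1-t)^2}t\sum_{k\ge0}t^k\,\Ex\,\ell(w_k).
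\]
This tends to $0$ as $t\to1$, because $\Ex\,\ell(w_k)=o(k)$.
\end{proof}

\begin{Prop}\label{prop:fixed}
Let $X$ be a $\Gam$-space with vanishing drift and $\dim X<\infty$. If $Tx=x$, then $x$ is fixed by $\Gam$.
\end{Prop}

\begin{proof}
Put $C:=C(x)$. We proceed in two steps.

\medskip\noindent
\textit{Step I. Every affine Lipschitz function on $C$ is constant.}
Let $V$ be the space of these functions modulo constants, normed by the Lipschitz constant. It has finite dimension by Lemma~\ref{lem:cubes}(i). The formula $(\rho(\gam)\xi)(f):=\xi(f\circ\gam)$ defines an isometric representation of $\Gam$ on $V^*$, which is therefore orthogonal for some scalar product. The map $b\colon\Gam\to V^*$ given by
\[
b(\gam)(f):=f(\gam x)-f(x)
\]
is a cocycle for $\rho$. By (F3) there is some $\xi$ with $b(\gam)=\rho(\gam)\xi-\xi$ for all $\gam$. Applying \eqref{eq:jensenT} to $\pm f$ and using $Tx=x$, we get $\sum\mu(\gam)b(\gam)=0$, that is, $\xi=\sum\mu(\gam)\rho(\gam)\xi$. Euclidean balls are strictly convex, so $\xi$ is invariant and $b=0$. Thus every affine Lipschitz function is constant on $\Gam x$, and hence on $C$.

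\medskip\noindent
\textit{Step II. The set $C$ is a single point.}
For $z\in X$ let
\[
J_i(z):=\sum_\gam\mu_{e_i}(\gam)\,d(z,\gam x)-d(z,e_i(x)).
\]
This is non-negative by \eqref{eq:jensen}. The first inequality of \eqref{eq:jensenT} and $Tx=x$ give
\[
\sum_ic_iJ_i(z)\le\sum_\gam\mu(\gam)\,d(z,\gam x)-d(z,x).
\]
For $z=w_k^{-1}x$, the right-hand side has expectation $u_{k+1}-u_k$, where $u_k:=\Ex\,d(x,w_kx)$. Since $u_k=o(k)$, these differences come arbitrarily close to $0$. So there are points $z_j\in\Gam x$ with $\sum_ic_iJ_i(z_j)\to0$, and then $J_i(z_j)\to0$ for every $i$.

After passing to a subsequence, the functions $d(z_j,\cdot)-d(z_j,x)$ converge pointwise on $C$ to a $1$-Lipschitz function $h$. Every expression $e$ occurs among the $e_i$, and therefore
\[
h(e(x))=\sum_\gam\mu_e(\gam)\,h(\gam x).
\]
Applied to $e$, $e'$ and $(e,e',t)$, this shows that
\[
h(\sig(e(x),e'(x),t))=(1-t)\,h(e(x))+t\,h(e'(x))
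\]
for rational $t$. By continuity, $h$ is affine on $C$. By Step~I it is constant, and Lemma~\ref{lem:cubes}(ii) shows that $C$ has only one point.
\end{proof}

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. Let $X$ be a $\Gam$-space, and let $p_j\in X$ and $r_j>0$ be such that $D(p_j)/r_j$ is bounded. Then the action and the bicombing pass to the ultralimit $\lim_\omega(X,d/r_j,p_j)$, see \cite[Section~I.5]{Bri} for this construction. We call the resulting $\Gam$-space a \emph{rescaled limit} of $X$. On it, each $T_k$ acts coordinatewise, and by \eqref{eq:tail} so does $T$.

\begin{Prop}\label{prop:class}
Let $\mathcal X$ be a class of $\Gam$-spaces which is closed under rescaled limits. Suppose that each member has finite dimension and vanishing drift. Then $\Gam$ has a fixed point in every $X\in\mathcal X$.
\end{Prop}

\begin{proof}
Suppose that $X\in\mathcal X$ has no fixed point. We begin with a standard rescaling argument, compare \cite[Section~6]{Sha}. For each $j$ there is a point $p_j$ such that $D\ge D(p_j)/2$ on $B(p_j,jD(p_j))$. Otherwise we could halve $D$ again and again along a Cauchy sequence, whose limit would be fixed. Hence $D\ge1/2$ everywhere on
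\[
X':=\lim\nolimits_\omega(X,d/D(p_j),p_j)\in\mathcal X.
\]
By Lemma~\ref{lem:almost}, there are $x_j\in X'$ with $d(x_j,Tx_j)\to0$. The base point $x$ of $\lim_\omega(X',d/D(x_j),x_j)\in\mathcal X$ then satisfies $Tx=x$ and $D(x)=1$. This contradicts Proposition~\ref{prop:fixed}.
\end{proof}

We can now prove the main result and its corollary.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n:=\dim X$, and let $\mathcal X$ be the class of all $\Gam$-spaces of combinatorial dimension at most $n$. By Lemma~\ref{lem:dimensions}, it contains $X$ with its equivariant bicombing, and its members have finite dimension. It is closed under rescaled limits by Theorem~\ref{thm:dress}. Its members have vanishing drift by Lemma~\ref{lem:free}, Proposition~\ref{prop:N} and Lemma~\ref{lem:measure}. So Proposition~\ref{prop:class} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
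For (i), let $\dimc X\le n$. A fixed point in $\E X$ bounds the orbits in $X$, so it suffices to know that $\dimc\E X\le n$. We recall the argument from \cite{JorL}. Let $(f_i)_{i\in I_n}$ be points of $\E X$ and let $\eps>0$. By the description of $\E X$ in terms of extremal functions \cite[Section~3]{Lan}, there are $x_i\in X$ with
\[
d(x_i,x_{-i})\ge d(x_i,f_i)+d(f_i,f_{-i})+d(f_{-i},x_{-i})-\eps.
\]
By the triangle inequality, \eqref{eq:dress} for the $x_i$ implies \eqref{eq:dress} for the $f_i$ up to an error of $2(n+1)\eps$. Now let $\eps\to0$.

For (ii), a Helly group acts properly on a hyperconvex space of finite combinatorial dimension \cite[Theorem~1.5]{CCGHO}. The image of $\Gam$ fixes a point there and is thus finite.
\end{proof}

\begin{Expl}\label{ex:sharp}
Each of the main hypotheses of Theorem~\ref{thm:main} is needed.
\begin{enumerate}[(i)]
\item Every infinite finitely generated group acts with unbounded orbits on the injective hull of its word metric. So the dimension must be finite.
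\item A cocompact lattice in a simple group of rank one is hyperbolic, and its injective hull has finite dimension \cite{Lan}. This includes the cocompact lattices in ${\rm Sp}(n,1)$, $n\ge2$, which have property (T).
\item A lattice in ${\rm SL}_n(\mathbb Q_p)$ acts with unbounded orbits on the extended building of ${\rm GL}_n(\mathbb Q_p)$, which is hyperconvex of dimension $n$ \cite{Hae2}. So $G$ must be a real group.
\end{enumerate}
\end{Expl}


\section{The Case of CAT(0) Spaces}

For a CAT(0) space, $\dim X$ is Kleiner's geometric dimension \cite[Theorem~A]{Kle}. An upper bound on it passes to ultralimits \cite[Lemma~11.1]{Lyt}, and $\dim(Y\times\R)=\dim Y+1$.

Two adjustments are needed for complexes. Euclidean cells contain circles, so Lemma~\ref{lem:circle} has to be replaced. Moreover, the class of complexes is not closed under rescaled limits. After subdividing barycentrically twice, we may assume that the complex and the action are simplicial, see \cite[Chapter~I.7]{Bri}.

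\begin{Lem}\label{lem:complex}
A piecewise Euclidean simplicial complex $X$ with finitely many isometry types of simplices is ${\rm SL}_2$-free.
\end{Lem}

\begin{proof}
Let $H$ and $\delta$ be as in the definition, and let $H_0\subset H$ be countable and dense. There are maps $\psi_j\colon H_0\to X$ with $\lim_\omega d(\psi_j(h),\psi_j(h'))=\delta(h,h')$. Write $X^{(k)}$ for the $k$-skeleton, with $X^{(-1)}:=\emptyset$. Let $k$ be minimal such that $\lim_\omega d(\psi_j(h),X^{(k)})=0$ for all $h\in H_0$. We may then assume that the $\psi_j$ take values in $X^{(k)}$. By minimality, there are $h_0\in H_0$ and $\eta>0$ with $d(\psi_j(h_0),X^{(k-1)})>2\eta$ for $\omega$-almost all $j$.

As there are finitely many shapes, \cite[Lemma~I.7.9]{Bri} provides $\eps\in(0,\eta)$ with the following property. If $x,y\in X^{(k)}$ satisfy $d(x,X^{(k-1)})\ge\eta$ and $d(x,y)<\eps$, then $y$ lies in the $k$-simplex containing $x$, and $d(x,y)$ is their Euclidean distance. Place the $k$-simplex containing $\psi_j(h_0)$ in $\R^k$ with this point at the origin, and take $\omega$-limits. We obtain a distance preserving map from $\{h\in H_0:\delta(h_0,h)<\eps/2\}$ to $\R^k$. Extending it by continuity and translating in $H$, we get a map $\iota$ from a neighborhood of $1\in H$ to $\R^k$ with
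\[
|\iota(h)-\iota(h')|=\delta(h,h').
\]

Choose a symmetric neighborhood $U$ of $1$ so small that $\iota$ is defined on $U^3$ and that $\iota(U)$ and $\iota(U^3)$ have the same affine hull $A$. For $g\in U^2$, there is a unique isometry $\rho(g)$ of $A$ with $\rho(g)\iota(h)=\iota(gh)$ for all $h\in U$, and it depends continuously on $g$. If $g\in U$, uniqueness shows that this identity even holds for all $h\in U^2$. Hence $\rho(gg')=\rho(g)\rho(g')$ for $g,g'\in U$.

So $\rho$ is a local homomorphism, and it induces a homomorphism of Lie algebras $\mathfrak{sl}_2(\R)\to\mathfrak{so}(l)\ltimes\R^l$, where $l=\dim A$. Any such homomorphism is zero. Thus $\delta(1,g)=0$ for $g$ near $1$, and $\delta=0$ because $H$ is connected.
\end{proof}

For symmetric measures with finite second moment, the next statement can also be derived from \cite{Ize}, as in \cite{IzeK}.

\begin{Prop}\label{prop:cat}
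If $\Gam$ acts with vanishing drift on a complete {\rm CAT(0)} space $X$ with $\dim X<\infty$, then $\inf_XD=0$.
\end{Prop}

\begin{proof}
Let $X$ be a counterexample of minimal dimension, with $D\ge\eps>0$. Choose $x_j$ with $d(x_j,Tx_j)\to0$, and put $r_j:=D(x_j)$ and $d_j:=d(x_0,x_j)$. After passing to a subsequence, we are in one of two cases.

\medskip\noindent
\textit{Case 1. The sequence $d_j/r_j$ is bounded.}
Then the constant sequence $x_0$ defines a point of $\lim_\omega(X,d/r_j,x_j)$, which each $\gam$ moves by at most $\ell(\gam)/\eps$. So this limit has vanishing drift. Its base point $x$ satisfies $Tx=x$ and $D(x)=1$, contradicting Proposition~\ref{prop:fixed}.

\medskip\noindent
\textit{Case 2. One has $d_j/r_j\to\infty$.}
Let $\xi_j$ be the unit speed geodesic from $x_0$ to $x_j$, and put $R_j:=(d_j/r_j)^{1/2}$. Then $R_j\to\infty$ and $R_jr_j/d_j\to0$. Since $r_j\ge\eps$, also $R_j/d_j\to0$. For fixed $t\in\R$ and large $j$, inequality \eqref{eq:conical} gives
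\[
d\bigl(\xi_j(R_j+t),\gam\xi_j(R_j+t)\bigr)\le\ell(\gam)+\frac{R_j+t}{d_j}\,|\gam|\,r_j.
\]
Hence $X':=\lim_\omega(X,d,\xi_j(R_j))$ is a $\Gam$-space with $D\ge\eps$, and it contains a line $\xi$ with $d(\xi(t),\gam\xi(t))\le\ell(\gam)$ for all $t$ and $\gam$.

The union of the lines parallel to $\xi$ is a closed convex $\Gam$-invariant set, and it splits as $Y\times\R$ \cite[Theorem~II.2.14]{Bri}. The group preserves this splitting and acts on $\R$ by translations, which are trivial by (F3). So the copy of $Y$ through $\xi(0)$ is invariant. It has vanishing drift, satisfies $D\ge\eps$, and $\dim Y<\dim X$. This contradicts the choice of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cat}]
In case (i), the drift vanishes by Lemma~\ref{lem:complex}, Proposition~\ref{prop:N} and Lemma~\ref{lem:measure}. So $\inf D=0$ by Proposition~\ref{prop:cat}. Let $n$ be the dimension of the complex. The barycentric coordinates $b_v\colon X\to[0,1]$, indexed by the vertices, have a common Lipschitz constant $\Lambda$. Choose $x$ with
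\[
\Lambda D(x)<\eta:=\frac1{2(n+1)^2}.
\]
At most $n+1$ coordinates of $x$ are non-zero, and the largest is at least $1/(n+1)$. So there is some $t\in[\eta,1/(n+1))$ with $|b_v(x)-t|\ge\eta$ for all $v$. The set $W:=\{v:b_v(x)>t\}$ is non-empty and spans a simplex. For $s\in S$ we have
\[
sW=\{v:b_v(sx)>t\}=W.
\]
Thus $\Gam$ fixes the barycenter of this simplex.

For (ii), let $\mathcal X$ be the class of CAT(0) $\Gam$-spaces of dimension less than $\dim\fa$. It is closed under rescaled limits. By Lemma~\ref{lem:measure} and Proposition~\ref{prop:class}, it suffices to show that $N=0$ for every $X\in\mathcal X$. Suppose that $N\ne0$. Since $G$ is simple, the Weyl group acts irreducibly on $\fa$, so $N$ is a norm. The pseudometric of Proposition~\ref{prop:averaging} satisfies
\[
\lim_{t\to\infty}\frac1t\,\delta(\exp tv,\exp tv')=N(v'-v)
\]
and is finitely representable in $X$. By a diagonal argument, a countable dense subset of $(\fa,N)$ embeds isometrically into an ultralimit of rescaled copies of $X$. This ultralimit is complete, so it contains $(\fa,N)$. Hence $\dim X\ge\dim\fa$, a contradiction.
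\end{proof}

\begin{Rem}\label{rem:center}
Theorems~\ref{thm:main} and \ref{thm:cat} remain true if $G$ has finite center $Z$. The fixed point set of the finite group $\Gam\cap Z$ is non-empty. It is hyperconvex if $X$ is \cite[Proposition~1.2]{Lan}. If $X$ is CAT(0), it is closed and convex, and in the cellular case it is a subcomplex of the barycentric subdivision. One then applies the theorems to the action of $\Gam/(\Gam\cap Z)$ on this set.
\end{Rem}


\end{document}
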